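\documentclass{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fK}{\mathfrak K}
\newcommand{\fV}{\mathfrak V}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\fgl}{\mathfrak{gl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
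\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GSp}{\operatorname{GSp}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\loc}{\mathrm{loc}}

\title[The Weak Leopoldt Conjecture for Elliptic Curves]
{On the Weak Leopoldt Conjecture for Elliptic Curves over Totally Real Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11R23; Secondary 11F80, 11G05}
\keywords{Weak Leopoldt conjecture, fine Selmer groups, Bloch--Kato conjecture, Galois deformations, potential automorphy}

\begin{document}
\begin{abstract}
Let $E$ be an elliptic curve without complex multiplication over a totally real field $F$, and let $p$ be an odd prime above which $E$ is potentially ordinary or potentially multiplicative. We prove the weak Leopoldt conjecture for $E$ over the cyclotomic $\Z_p$-extension of $F$, provided that the image of $G_{F(\zeta_p)}$ in $\PGL(E[p])$ is not a $p$-group. Nothing is assumed about the rank of $E$ or the Galois group of $F$. More precisely, we prove that $H^2(G_{F,S},V_pE(j))$ vanishes for every $j\geq2$, and we obtain the dimension formula predicted by Bloch and Kato for these twists. The proof uses no Euler system. A nonzero class would place a reducible four-dimensional representation on a generically irreducible ordinary family. We show that such a family is potentially automorphic on a definite unitary group, where the reducible representation cannot occur.
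\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The weak Leopoldt conjecture}
Let $p$ be an odd prime, $F$ a number field, and $F_\infty$ its cyclotomic $\Z_p$-extension. Let $E/F$ be an elliptic curve, and let $S$ be a finite set of finite places containing those above $p$ and those of bad reduction. Write $F_S$ for the maximal extension of $F$ unramified outside $S$ and infinity, and $G_{F,S}=\Gal(F_S/F)$. The following conjecture is a basic hypothesis in the Iwasawa theory of $E$; see \cite{Gre89} and \cite[Section~1.3 and Appendix~B]{PR95}.

\begin{conjecture}\label{conj:wl}
One has $H^2(\Gal(F_S/F_\infty),E[p^\infty])=0$.
\end{conjecture}

An equivalent assertion is that the fine Selmer group of $E$ over $F_\infty$ is cotorsion over the Iwasawa algebra \cite[Lemma~3.1]{CS05}. Kato \cite[Theorem~12.4]{Kato04} proved Conjecture~\ref{conj:wl} when $E$ is defined over $\Q$ and $F/\Q$ is abelian. Over other fields it follows from Mazur's control theorem \cite{Maz72} when $E$ has good ordinary reduction above $p$ and its $p^\infty$-Selmer group is finite. Kato's proof rests on an Euler system on modular curves, for which no replacement is known over a general totally real field.

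We call $E$ \emph{nearly ordinary at $p$} if it has potentially good ordinary or potentially multiplicative reduction at every place above $p$. We prove the following theorem.

\begin{theorem}\label{thm:main}
Let $F$ be totally real, let $E/F$ be an elliptic curve without complex multiplication, and let $p$ be an odd prime. Suppose that
\begin{enumerate}
\item[\textup{(i)}] $E$ is nearly ordinary at $p$;
\item[\textup{(ii)}] the image of $G_{F(\zeta_p)}$ in $\PGL(E[p])$ is not a $p$-group.
\end{enumerate}
Then Conjecture~\ref{conj:wl} holds for $E$ over $F$.
\end{theorem}

Condition (ii) allows $E[p]$ to be reducible, and it excludes only finitely many $p$ by Serre's open image theorem. When the image is large, it is inherited by all totally real extensions.

\begin{corollary}\label{cor:all}
Let $F$ be totally real, let $p$ be odd, and let $E/F$ be nearly ordinary at $p$. Suppose that the image of $G_F$ in $\GL(E[p])$ contains $\SL_2(\F_p)$. Then Conjecture~\ref{conj:wl} holds for $E$ over every finite extension of $F$ that is totally real or CM.
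\end{corollary}

\subsection{Selmer groups of Tate twists}
Let $F$ be totally real, and let $\eps$ be the $p$-adic cyclotomic character. Let $V$ be either $V_pE$, for an elliptic curve $E/F$, or the $p$-adic representation of a Hilbert newform over $F$ of parallel weight two and trivial character, normalized so that $\det V=\eps$. In both cases we exclude complex multiplication. Consider the following conditions.
\begin{enumerate}
\item[(O)] For every $v\mid p$ there is a $G_{F_v}$-stable line in $V$ on which an open subgroup of inertia acts by $\eps$.
\item[(H)] Some element of $G_{F(\zeta_p)}$ has two distinct eigenvalues on the residual representation $\overline V$.
\end{enumerate}
For $V=V_pE$ they follow from conditions (i) and (ii) of Theorem~\ref{thm:main}. That theorem is a consequence of a statement about individual twists.

\begin{theorem}\label{thm:twists}
Let $p$ be odd, let $V$ satisfy \textup{(O)} and \textup{(H)}, and let $S$ contain the places above $p$ and those at which $V$ ramifies. For every integer $j\geq2$ one has
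\[
H^1_f(F,V(-j))=0,\qquad H^2(G_{F,S},V(j))=0,\qquad \dim H^1_f(F,V(j))=[F:\Q].
\]
\end{theorem}

The function $L(E/F,s)$ vanishes to order $[F:\Q]$ at $s=1-j$, so the last equality is the one conjectured by Bloch and Kato \cite{BK90}. The second is a case of Jannsen's conjecture \cite{Jan89}. Vanishing theorems for adjoint Selmer groups over totally real and CM fields are due to Newton and Thorne \cite{NT23} and to A'Campo, Hevesi, Thorne and Whitmore \cite{AHTW26}. These concern motives of even weight, and $V$ does not occur in them.

\subsection{Potential automorphy in families}
Let $v\mid p$, and let $\psi=(\psi_1,\dots,\psi_4)$ be characters of the inertia group $I_v$ that factor through $\cO_{F_v}^\times$. A four-dimensional representation of $G_{F_v}$ over a domain is \emph{triangular of type $\psi$} if, over an algebraic closure of the fraction field, it has a stable increasing full flag such that $I_v$ acts by $\psi_i$ on the $i$th graded piece. We say that $\psi$ is \emph{dominant} if $\psi_i=\eps^{-h_i}$ on an open subgroup, with integers $h_1<\dots<h_4$. Let $\cO$ be the ring of integers of a finite extension $L/\Q_p$.

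\begin{theorem}\label{thm:family}
Let $p$ be odd and let $F$ be totally real. Let $C$ be a complete Noetherian local $\cO$-algebra that is a domain, and let $x:C\to\cO$ be an $\cO$-algebra homomorphism. Let $\rho:G_{F,S}\to\GSp_4(C)$ be continuous with multiplier $\eps^{-3}$. Suppose that
\begin{enumerate}
\item[\textup{(i)}] at each $v\mid p$, $\rho$ is triangular of a continuous $C^\times$-valued type whose specialization at $x$ is dominant;
\item[\textup{(ii)}] for some continuous $\cO$-algebra map $z:C\to\overline\Q_p$, the image of $\rho_z$ is Zariski dense in $\GSp_4$;
\item[\textup{(iii)}] some element of $\bar\rho(G_{F(\zeta_p)})$ has a simple eigenvalue.
\end{enumerate}
Then there are a finite totally real extension $F'/F$, a CM quadratic extension $K/F'$, and an automorphic representation of a totally definite unitary group in four variables for $K/F'$ whose Galois representation is $(\rho_x|_{G_K})^{\mathrm{ss}}$.
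\end{theorem}

Here both $\bar\rho$ and $\rho_x$ may be reducible. The proof develops Thorne's method of close approximation for $\GL_2$ \cite{Tho26}. From that paper we take the idea of approximating by an automorphic representation modulo a high power of $p$, and of linking the two points of a patched ring by Hensel's lemma with constants that do not depend on the base field. In rank four, the approximations available have unramified coefficients and acquire new ramification. We therefore approximate over a two-dimensional ring $W[[t]]$. Its characteristic-$p$ point is used for Taylor's Ihara avoidance argument \cite{Tay08}, in the spirit of \cite{SW99,Tho15}.

To deduce Theorem~\ref{thm:twists}, we consider the ordinary deformations of
\[
\eps^{j-2}\oplus V(-2)\oplus\eps^{-j-1}.
\]
A nonzero class in $H^1_f(F,V(-j))$ gives reducible families in two opposite parabolic subgroups. They meet in too small a dimension to exhaust the deformation space, so there is also an irreducible family. This use of Grothendieck's connectedness theorem goes back to Skinner and Wiles \cite{SW99}; see also \cite{Zhang26}. Theorem~\ref{thm:family} then contradicts the classification of unitary representations. The argument reverses the method of Ribet \cite{Rib76} and Bella\"iche--Chenevier \cite{BC09}, in which irreducible families produce Selmer classes.

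We do not treat $p=2$, supersingular primes, or the primes excluded by (H). Our results concern the fine Selmer group, and they do not give Mazur's conjecture for the full Selmer group.

\subsection{Organization and notation}
Section~\ref{sec:inputs} states the results from deformation theory and the theory of automorphic forms that we use. Theorem~\ref{thm:family} is proved in Section~\ref{sec:family}, and the remaining statements in Section~\ref{sec:selmer}.

The prime $p$ is always odd. We write $\varpi$ for a uniformizer of $\cO$, $k$ for its residue field, and $G_v$ for a decomposition group at $v$. Frobenius elements are geometric. We write $\ell(Y)$ for the length of a finite module $Y$ and $Y^\vee$ for its Pontryagin dual.

Let $\mathcal G_4$ be the group of \cite[Section~2.1]{CHT08}. Given a CM extension $K/F'$, a representation $G_{F'}\to\GSp_4$ with multiplier $\eps^{-3}$ determines a homomorphism $G_{F'}\to\mathcal G_4$ with the same multiplier and the same restriction to $G_K$ \cite[Section~1.1]{BGGT14}. We denote both by the same letter. The adjoint representation of the latter is $\fgl_4=\fsp_4\oplus\fsp_4^\perp$, with the natural action on $\fsp_4^\perp$ twisted by the quadratic character of $K/F'$. A complex conjugation fixes a subspace of dimension $4$ in $\fsp_4$ and of dimension $6$ in $\fgl_4$.

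\section{Arithmetic inputs}\label{sec:inputs}

\subsection{Deformation rings and Galois cohomology}
In this subsection $F$ is totally real of degree $d$.

\begin{lemma}\label{lem:presentation}
Let $\bar r$ be a representation of $G_{F,\Sigma}$ in $\GSp_4$ or $\mathcal G_4$, over $k$ or over $L$, and put $\mathfrak g=\fsp_4$ or $\fgl_4$ accordingly. Let $T\subsetneq\Sigma$ contain the places above $p$. Let $R^\square$ and $R_v^\square$ be the global and local lifting rings with fixed multiplier. Then
\[
R^\square\simeq\Bigl(\widehat\bigotimes_{v\in T}R_v^\square\Bigr)[[X_1,\dots,X_a]]/(f_1,\dots,f_b),
\]
where $a$ is the dimension of the relative tangent space and
\[
a-b=(1-|T|)\dim\mathfrak g-\sum_{v\mid\infty}\dim\mathfrak g^{G_v}.
\]
\end{lemma}
\begin{proof}
Consider the cone, shifted by $-1$, of the restriction map on cochains of positive degree
\[
C^{\geq1}(G_{F,\Sigma},\mathfrak g)\longrightarrow\bigoplus_{v\in T}C^{\geq1}(G_v,\mathfrak g).
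\]
Its $H^1$ is the relative tangent space, and its $H^2$ contains the obstructions. Since $T$ omits a finite place of $\Sigma$, its $H^3$ vanishes by Poitou--Tate duality. The Euler characteristic formulas give the stated value of $h^1-h^2$.
\end{proof}

\begin{lemma}\label{lem:density}
Let $C$ be a complete Noetherian local domain with finite residue field, let $z:C\to\overline\Z_p$ be continuous, and let $n\geq1$. The points $C\to\overline\Z_p$ congruent to $z$ modulo $p^n$ are Zariski dense in $\Spec C$.
\end{lemma}
\begin{proof}
They form an affinoid neighbourhood of $z$ in the rigid generic fibre. An element of $C$ vanishing on it is nilpotent in the completion of $C[1/p]$ at $z$, and $C$ embeds in this completion.
\end{proof}

\begin{lemma}\label{lem:soule}
For every odd $i\geq1$, we have $H^2(G_{F,S},\Q_p(-i))=0$, and
\[
H^1(G_{F,S},\Q_p(-i))\longrightarrow\bigoplus_{v\mid p}H^1(G_v,\Q_p(-i))
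\]
is bijective.
\end{lemma}
\begin{proof}
The local groups away from $p$ vanish. By Poitou--Tate duality, the kernel is therefore dual to a subspace of $H^2(G_{F,S},\Q_p(i+1))$, which is zero by Soul\'e's theorem \cite{Sou81}. The target has dimension $d$, and the source has dimension $d+\dim H^2(G_{F,S},\Q_p(-i))$.
\end{proof}

\begin{lemma}\label{lem:adjoint}
Let $V$ be as in Theorem~\ref{thm:twists}. The space of classes in $H^1(G_{F,S},\ad^0V)$ along which the lines in \textup{(O)} deform to stable lines has dimension at most $d$.
\end{lemma}
\begin{proof}
The action of inertia on the deformed lines gives a linear map from this space to one of dimension $d$. A deformation in the kernel is potentially ordinary as a $\Q_p$-representation, and hence de Rham. Thus the kernel lies in $H^1_g(F,\ad^0V)$. This group equals $H^1_f(F,\ad^0V)$, because the Weil--Deligne representations of $V$ are generic. It vanishes for Hilbert newforms without complex multiplication by \cite[Theorem~B]{NT23}. An elliptic curve becomes modular over a totally real extension \cite{Tay02,Win09}, and restriction is injective on cohomology in characteristic zero.
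\end{proof}

\subsection{Two applications of Moret-Bailly's theorem}
We use this theorem in the form \cite[Proposition~3.1.1]{BGGT14}. A smooth geometrically connected variety over a totally real field, with a point at every real place, has a point over a totally real extension. The extension can be taken linearly disjoint from a given finite one, and split at finitely many places at which the point lies in prescribed nonempty open sets.

\begin{lemma}\label{lem:embedding}
Let $F$ be totally real, let $G$ be a finite group, and let $\Phi$ be a normal subgroup of odd order. Every surjection $\varphi:G_F\to G/\Phi$ lifts, over some finite totally real extension $F_1/F$, to a surjection $G_{F_1}\to G$.
\end{lemma}
\begin{proof}
Let $U$ be the open subset of the regular representation on which $G$ acts freely, and let $Y$ be the twist of $U/\Phi$ by $\varphi$. A point of $Y$ over an extension of $F$ gives a lift of $\varphi$, up to conjugation by $\Phi$. Every lift arises in this way, by Hilbert's Theorem~90. Involutions of $G/\Phi$ lift to involutions of $G$, so $Y$ has real points.

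For each $g\in\Phi$ choose a different place split in the field of $\varphi$, and prescribe there the unramified lift sending Frobenius to $g$. Apply Moret-Bailly's theorem with $F_1$ disjoint from the field of $\varphi$. The image of the resulting lift surjects onto $G/\Phi$ and meets every conjugacy class of $\Phi$. It therefore equals $G$.
\end{proof}

\begin{proposition}\label{prop:dwork}
Let $F_1$ be totally real, and let $r_0:G_{F_1}\to\GSp_4(W(k)/p^N)$ have multiplier $\eps^{-3}$. There are a finite totally real extension $F_2/F_1$, linearly disjoint from any given finite extension, a finite extension $k'/k$, and a representation
\[
y:G_{F_2}\longrightarrow\GSp_4(W(k'))
\]
with multiplier $\eps^{-3}$ and $y\equiv r_0\pmod{p^N}$. Moreover, $y$ is attached to a regular algebraic polarized cuspidal representation of $\GL_4$ that is ordinary of weight zero.
\end{proposition}
\begin{proof}
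For $N=1$ this is \cite[Theorem~3.1.2]{BGGT14}. Its proof uses the Dwork family of \cite[Section~4]{BGHT11}, a prime $\lambda\mid p$ of the coefficient field that is unramified over $p$, and an auxiliary prime $\lambda'$. Moret-Bailly's theorem is applied to the cover of the base that parametrizes symplectic identifications of the sheaves modulo $\lambda$ and $\lambda'$ with given representations. Automorphy and ordinarity of the resulting fibre are deduced from the identification at $\lambda'$ and from conditions on the valuations of the parameter.

We use the same proof with the identification modulo $\lambda^N$, as in \cite{GHK10}. It suffices to check that the new cover has real points and is geometrically connected. All involutions of multiplier $-1$ are conjugate under $\Sp_4(W(k')/p^N)$, which gives the real points. No proper subgroup of $\Sp_4(W(k')/p^N)$ surjects onto $\Sp_4(k')$ \cite[Theorem~1.3]{Vas03}. Hence surjectivity of geometric monodromy modulo $\lambda\lambda'$ implies its surjectivity modulo $\lambda^N\lambda'$.
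\end{proof}

\subsection{Ordinary forms on unitary groups}\label{ss:unitary}
Let $F'$ be totally real of degree $d$, and let $K/F'$ be a CM quadratic extension unramified at all finite places. There is a unitary group $\mathbf U$ in four variables for $K/F'$ that is compact at infinity and quasi-split at all finite places. Let $S$ be a finite set of places containing those above $p$, and let $v_a\notin S$ be another finite place. We assume that all these places split in $K$, and we choose a place of $K$ above each.

Let $\bar r:G_{F',S}\to\mathcal G_4(k)$ have multiplier $\eps^{-3}$ and be trivial on $G_v$ for $v\in S$. Assume that $\zeta_{p^2}\in F'_v$ for $v\in S$, that $[F'_v:\Q_p]>7$ for $v\mid p$, and that $\cO$ is sufficiently large. Put
\[
\Lambda=\cO\Bigl[\Bigl[\prod_{v\mid p}(\cO_{F'_v}^\times/\text{torsion})^4\Bigr]\Bigr].
\]
This is a power series ring in $4d$ variables, and it carries a universal type $\psi_v$ for each $v\mid p$. For $v\in S$ prime to $p$, choose four distinct tame characters $\chi_{v,i}:I_v\to\cO^\times$ of order dividing $p^2$. The symbol $*$ denotes either $\chi$ or $1$, where $1$ means that all $\chi_{v,i}$ are replaced by the trivial character.

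Let $R^*_\loc$ be the completed tensor product over $v\in S$ of the following rings of \cite[Section~3.3]{Tho15}. For $v\mid p$ take the ordinary lifting ring $R_v^\triangle$ over the component of weight space just specified. For $v\nmid p$ take the ring of lifts on which each $\sigma\in I_v$ has characteristic polynomial $\prod_i(X-\chi_{v,i}(\sigma))$.

\begin{theorem}\label{thm:local}
\begin{enumerate}
\item[\textup{(i)}] We have $R^1_\loc/\varpi=R^\chi_\loc/\varpi$. Every irreducible component of $\Spec R^*_\loc$ has characteristic zero and dimension $1+16|S|+10d$.
\item[\textup{(ii)}] The scheme $\Spec R^\chi_\loc$ is irreducible, and remains so on enlarging $\cO$.
\item[\textup{(iii)}] The ring $(R^1_\loc)_{\mathrm{red}}/\varpi$ is generically reduced.
\item[\textup{(iv)}] For $v\mid p$, a lift to a complete local $\Lambda$-algebra that is a domain factors through $R_v^\triangle$ if and only if it is triangular of type $\psi_v$.
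\end{enumerate}
\end{theorem}
\begin{proof}
See Corollary~3.12, Propositions~3.14--3.16 and Lemma~1.4 of \cite{Tho15}, with the correction \cite[Proposition~3.1]{ANT20}.
\end{proof}

Fix $\alpha\in k^\times$. A \emph{Taylor--Wiles set of level $m$} is a finite set $Q$ of split places outside $S\cup\{v_a\}$ such that, for each $v\in Q$, we have $q_v\equiv1\pmod{p^m}$ and $\alpha$ is a simple eigenvalue of $\bar r(\phi_v)$. Here $\phi_v$ is a Frobenius lift. Let $\tau_v$ generate the pro-$p$ part of tame inertia.

If $\gamma$ is a matrix over a complete local ring whose reduction has $\alpha$ as a simple eigenvalue, let $e(\gamma)$ be the corresponding idempotent of rank one. It is a polynomial in $\gamma$ whose coefficients depend only on the characteristic polynomial. At $v\in Q$ we consider the lifts $r$ satisfying
\begin{equation}\label{eq:tw}
r(\tau_v)=1+u_v\,e(r(\phi_v))
\end{equation}
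for a scalar $u_v$. They are represented by the power series ring in $u_v$ and the $16$ entries of $r(\phi_v)$, modulo $(1+u_v)^{q_v-1}-1$.

Let $\cM_Q^*$ be the dual of the module of ordinary forms on $\mathbf U$ of level $p^\infty$, with scalars extended to $\Lambda$. We use Iwahori level with the characters $*$ at the places of $S$ prime to $p$, a fixed torsion-free level at $v_a$, and hyperspecial level outside $S\cup Q\cup\{v_a\}$. At $v\in Q$ we use the kernel of the map from the parahoric subgroup of type $(3,1)$ to $\Z/p^m$ given by its last block. We localize at the eigensystem of $\bar r$, and at the eigenvalue $\alpha$ of the Hecke operator attached to that block. Let $\mathbf T^*_Q$ be the algebra generated over $\Lambda$ by the diamond operators and the spherical Hecke operators at split places.

\begin{theorem}\label{thm:hida}
\begin{enumerate}
\item[\textup{(i)}] The module $\cM^*_Q$ is free over $\Lambda[(\Z/p^m)^Q]$, of finite rank independent of $Q$. There is a Hecke-equivariant isomorphism $\cM_Q^1/\varpi\simeq\cM_Q^\chi/\varpi$. The spherical Hecke operators act on the diamond coinvariants of $\cM^1_Q$ through $\mathbf T^1_\varnothing$.
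\item[\textup{(ii)}] The ring $\mathbf T_Q^*$ is reduced and its classical points are Zariski dense. It carries a four-dimensional determinant of $G_K$ interpolating their Galois representations $r$. These satisfy $r^c\simeq r^\vee\eps^{-3}$, are triangular of type $\psi_v$ for $v\mid p$, and obey the above conditions at the other places of $S\cup Q$. The elements $1+u_v$ generate the diamond operators.
\item[\textup{(iii)}] A $\overline\Q_p$-point of $\mathbf T^1_\varnothing$ with dominant types is classical. Conversely, an ordinary, regular algebraic, conjugate self-dual cuspidal representation of $\GL_4$ over $K$ gives a point of $\mathbf T^1_\varnothing$ if its Galois representation lifts $\bar r$, is unramified outside $S$, and defines a point of $R^1_\loc$.
\end{enumerate}
\end{theorem}
\begin{proof}
Freeness and classicality are Hida theory, as in \cite[Section~2]{Ger19}; see also \cite[Section~4]{Tho15}. Base change and descent are in \cite{Lab11}, local-global compatibility is in \cite{Car12,Ger19}, and the determinant is obtained by \cite[Example~2.32]{Che14}.

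The assertions at $Q$ are those of \cite[Section~5]{Tho12}. We recall why they need no irreducibility of $\bar r$. For a contributing automorphic representation and $v\in Q$, the character in the cuspidal support that lifts $\alpha$ is linked to no other, since $\alpha$ is simple and $q_v\equiv1\pmod p$. The local component is therefore irreducibly induced from this character and an unramified representation of $\GL_3$, and its localized space of invariants is a line. This gives \eqref{eq:tw}. When the diamond operators act trivially the component is unramified, which gives the assertions on ranks and coinvariants.
\end{proof}

\section{Proof of Theorem \ref{thm:family}}\label{sec:family}
Whenever we enlarge $\cO$, we replace $C$ by an irreducible component through $z$ of its base change. This component surjects onto $\Spec C$, so it contains $x$. We may thus assume that $z$ takes values in $\cO$, and that the simple eigenvalue $\alpha$ in hypothesis (iii) lies in $k$.

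\subsection{A group over \texorpdfstring{$W[[t]]$}{W[[t]]}}
Write $\cO_0$ and $\varpi_0$ for the present $\cO$ and $\varpi$, and put $W=W(k)$, $B=W[[t]]$ and $\fn=(p,t)$. These objects are not changed by later enlargements of $\cO$. The map $t\mapsto\varpi_0$ is a surjection $B\to\cO_0$, whose kernel is generated by an Eisenstein polynomial $h$. We consider the three \emph{test points} of $B$ given by
\[
t\mapsto0,\qquad t\mapsto\varpi_0,\qquad B\to k((t)),
\]
and we call an element of $B$ \emph{admissible} if it vanishes at none of them. Define
\[
\fG=\{(g,u)\in\GSp_4(B)\times\Z_p^\times:\ \nu(g)=u^{-3},\ (g(\varpi_0),u)\in(\rho_z,\eps)(G_F)\},
\]
where $\nu$ is the multiplier. Let $\fK_i$ be the kernel of $\Sp_4(B)\to\Sp_4(B/h^i)$. Then $\fG$ is an extension of $(\rho_z,\eps)(G_F)$ by $\fK_1$.

Lift the element in hypothesis (iii) to $\fG$ and take its prime-to-$p$ part. We obtain $s\in\fG\cap\Sp_4(B)$, of finite order prime to $p$, whose reduction has $\alpha$ as a simple eigenvalue. Let $\fV\subset\Sp_4(B)$ be the closed normal subgroup of $\fG$ generated by $s$ and $\fK_2$. Let $\fV^\alpha$ be the set of its elements whose reduction has $\alpha$ as a simple eigenvalue.

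The image of $\fV$ at each test point is Zariski dense in $\Sp_4$. At $t=\varpi_0$ its closure is normal and not central, and at the other two points $\fK_2$ is already dense. Since $\fsp_4$ is perfect, the closed commutator subgroup of $\fK_i$ is $\fK_{2i}$. Hence $\fK_2$ is topologically finitely generated. So is $\fV$, since $\fV/\fK_2$ is $p$-adic analytic.

We also fix $\gamma_a=(g_a,u_a)\in\fG$ such that $\det(u_a\operatorname{Ad}g_a-1\mid\fgl_4)$ is admissible. To find it, first use the density of $\rho_z$ to arrange nonvanishing at $\varpi_0$, with $u_a\equiv-1\pmod p$. Then multiply by an element of $\fK_1$ to arrange it at $t=0$, and finally by an element congruent to $1$ modulo $th$ to arrange it modulo $p$. This is possible because the determinant is nonzero when $g_a$ is scalar.

\begin{lemma}\label{lem:uniform}
There is an admissible $\delta_0\in B$ with the following properties, for every finite $B$-module $Y$.
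\begin{enumerate}
\item[\textup{(i)}] The $B$-span of the $e(\gamma)$, for $\gamma\in\fV^\alpha$, contains $\delta_0M_4(B)$.
\item[\textup{(ii)}] The element $\delta_0$ kills $(\fsp_4\otimes Y)^{\fV}$ and the fixed vectors of $u_a\operatorname{Ad}g_a$ on $\fgl_4\otimes Y$.
\item[\textup{(iii)}] Let $\eta:\fV\to\fsp_4\otimes Y$ be a continuous cocycle with
\begin{equation}\label{eq:trace}
\tr\bigl(e(\gamma)\eta(\gamma)\bigr)=0\qquad(\gamma\in\fV^\alpha).
\end{equation}
Then $\delta_0\eta$ is a coboundary.
\end{enumerate}
\end{lemma}
\begin{proof}
The elements with these properties form an ideal. By prime avoidance, it suffices to find one that is nonzero at a given test point. Let $\kappa$ be the residue field of that point.

Over $\bar\kappa$, the $\Sp_4$-conjugates of $e(s)$ are the operators $\langle\,\cdot\,,w\rangle v$ with $\langle v,w\rangle=1$. They span $M_4(\bar\kappa)$, and (i) follows by Zariski density. For (ii), the modules in question are kernels of maps between finite free $B$-modules, tensored with $Y$. These maps are injective over $\kappa$, and hence split injective after localization.

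For (iii), we first show that a cocycle $\eta:\fV\to\fsp_4\otimes\kappa$ satisfying \eqref{eq:trace} is a coboundary. Let $\widetilde G$ be the Zariski closure of its graph in $\fsp_4\rtimes\Sp_4$ over $\bar\kappa$, and let $N_0$ be the identity component of the reduced kernel of $\widetilde G\to\Sp_4$. The set $\fV^\alpha$ contains a coset of an open subgroup, so its graph is dense in some component of $\widetilde G$.

Consider the \'etale scheme over that component consisting of the triples $(X,g,\lambda)$, where $\lambda$ is a simple eigenvalue of $g$ with projector $e_{g,\lambda}$. By \eqref{eq:trace}, the function $\tr(e_{g,\lambda}X)$ vanishes on one of its irreducible components. Translation by $N_0$ preserves this component, so $N_0$ is orthogonal to some $e_{g,\lambda}$. As $N_0$ is stable under $\Sp_4$, the previous paragraph gives $N_0=0$. Thus $\widetilde G^\circ$ is reductive.

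Now $\eta$ defines a self-extension of the simple $\widetilde G^\circ$-module $\bar\kappa^4$. It splits in every characteristic \cite[II.2.12]{Jantzen}. Hence $\eta$ is a coboundary on a normal subgroup of finite index. That subgroup has no invariants in $\fsp_4\otimes\kappa$, so $\eta$ is a coboundary.

Since $\fV$ is topologically finitely generated, the cocycles in (iii) are represented by a finitely generated $B$-module $\mathcal D$. Forming coboundaries gives a map $\mathcal D\to\fsp_4(B)^*$, which we have just shown to be injective over $\kappa$. It is therefore split injective after localization, and (iii) follows.
\end{proof}

\subsection{Choice of the base field}
Put $\delta=\delta_0^4$. Choose $n\geq2$ such that $p^n/\delta(t_0)^2$ has positive valuation for $t_0\in\{0,\varpi_0\}$. Then choose $N\geq n$ such that
\begin{equation}\label{eq:N}
\fn^N\subset(p^n,t\delta^2),\qquad \varpi_0^N\in p^n\cO_0.
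\end{equation}
These choices depend only on $\fG$, $s$ and $\gamma_a$. Let $\fG_N$ be the image of $\fG$ in $\GSp_4(B/\fn^N)\times(\Z/p^N)^\times$.

By Lemma~\ref{lem:embedding}, there is a totally real $F_1/F$ and a surjection
\[
(r_N,\eps\bmod p^N):G_{F_1}\longrightarrow\fG_N
\]
such that $r_N(\varpi_0)\equiv\rho_z\pmod{\varpi_0^N}$. Apply Proposition~\ref{prop:dwork} to $r_N(0)$, keeping the map to $\fG_N$ surjective, to obtain $F_2$ and $y$.

From now on $S$ consists of the places above $p$ and those at which $\rho$, $r_N$ or $y$ ramifies. Choose a CM quadratic extension of $F_2$ that is split at $S$ and is not contained in the field cut out by $\fG_N$. By \cite[Lemma~4.1.2]{CHT08}, there is a soluble totally real extension $F'/F_2$, disjoint from all these fields, over which the conditions of Section~\ref{ss:unitary} hold. We may require in addition that $G_v$ map trivially to $\fG_N$ for every $v$ above $S$. We again write $S$ for the set of these places, $K$ for the resulting CM field, and $d$ for $[F':\Q]$. Put $\bar r=r_N\bmod\fn$. Choose $v_a\notin S$, split in $K$, whose Frobenius maps to $\gamma_a$. Finally enlarge $\cO$ as needed, so that it also contains the coefficients of $y$.

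By Lemma~\ref{lem:uniform}(i), the span of $r_N(G_K)$ contains $\delta_0M_4(B/\fn^N)$. In particular $y|_{G_K}$ is absolutely irreducible, and it is cuspidal automorphic and ordinary by soluble base change. Both $y$ and $\rho_z$ are trivial modulo $p^n$ on $G_v$ for $v\in S$. A root of unity congruent to $1$ modulo $p^n$ is trivial. Hence inertia acts unipotently at the places of $S$ prime to $p$, and the types at $p$ factor through $\Lambda$. The same holds for $\rho$, since $z$ is injective on the roots of unity of the domain $C$.

Put $A=\cO[[t]]/(p,t)^N$ and $H=G_{K(\zeta_{p^\infty})}$. Let $\ad$ be the adjoint representation $\fgl_4(A)$ of $r_N:G_{F'}\to\mathcal G_4(A)$. For a finite $A$-module $Y$ and a Taylor--Wiles set $Q$ of level at least $N$, let $D_Q(Y)$ be the module of cocycles
\[
\eta:G_{F',S\cup\{v_a\}}\longrightarrow\ad(1)\otimes Y^\vee
\]
that vanish identically on $G_{v_a}$ and satisfy $\tr(e(r_N(\phi_v))\eta(\phi_v))=0$ for $v\in Q$.

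\begin{lemma}\label{lem:dual}
For every $m\geq N$ there is a Taylor--Wiles set $Q_m$ of level $m$, of cardinality $q$ independent of $m$, such that $\delta D_{Q_m}(A)=0$.
\end{lemma}
\begin{proof}
There are finitely many cocycles on $G_{F',S\cup\{v_a\}}$ with values in $\ad(1)\otimes A^\vee$. These and $r_N$ factor through a finite quotient independent of $m$. Consider the elements of the image of $H$ in this quotient on which $\bar r$ has $\alpha$ as a simple eigenvalue. For each of them choose, by Chebotarev's theorem, a place of level $m$ with that Frobenius. Every $\eta\in D_{Q_m}(A)$ then satisfies
\begin{equation}\label{eq:allsigma}
\tr\bigl(e(r_N(\sigma))\eta(\sigma)\bigr)=0
\end{equation}
for all $\sigma\in H$ for which the idempotent is defined. Coboundaries also satisfy \eqref{eq:allsigma}.

Put $H_0=H\cap\ker r_N$. By the choice of $K$, the group $G_{F'}/H_0$ has a central involution $\sigma_K$ that is nontrivial on $K$ and on which $r_N$ and $\eps$ are trivial. The group $r_N(H)$ is normal in $\fG_N$ and contains its commutator subgroup. It also contains the image of $s$, as one sees by taking the prime-to-$p$ part of a preimage in $G_K$. Thus it contains the image of $\fV$.

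Comparing \eqref{eq:allsigma} for $\sigma$ and $\sigma_0\sigma$ with $\sigma_0\in H_0$, we see from Lemma~\ref{lem:uniform}(i) that $\delta_0\eta$ vanishes on $H_0$. Since $\sigma_K$ acts by $-1$ on $\fsp_4^\perp$, the cocycle $\delta_0\eta$ is cohomologous to one with values in $\fsp_4(1)\otimes A^\vee$. By Lemma~\ref{lem:uniform}(iii), $\delta_0^2\eta$ is a coboundary on the normal subgroup of $G_{F'}$ consisting of the elements of $H$ that map into the image of $\fV$. By inflation-restriction and Lemma~\ref{lem:uniform}(ii), $\delta_0^3\eta$ is the coboundary of a vector. This vector is fixed by $G_{v_a}$, so it is killed by $\delta_0$.
\end{proof}

\subsection{Patching}
Let $P_m^*$ be the $R^*_\loc$-algebra representing the lifts of $\bar r$ to $G_{F',S\cup Q_m\cup\{v_a\}}$, with multiplier $\eps^{-3}$, that satisfy \eqref{eq:tw} and restrict to the given local lifts at $S$. No condition is imposed at $v_a$. By Lemma~\ref{lem:presentation} with $T=S\cup Q_m$, it is the quotient of $R^*_\loc[[X_1,\dots,X_a]]$ by the elements $(1+u_v)^{q_v-1}-1$ and by $b$ further elements, where
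\begin{equation}\label{eq:g}
a-b=16-16|S|-6d+q.
\end{equation}
Here $a$ is bounded independently of $m$, and the same equations serve for both choices of $*$.

Let $\Gamma_m$ be the quotient of this Galois group in which $\ker\bar r$ is replaced by its maximal pro-$p$ quotient. Define $\Gamma_0$ likewise, with $Q=\varnothing$. The number of generators of $\Gamma_m$ is bounded, so a fixed finitely generated free profinite group $\fF$ surjects onto every $\Gamma_m$. Passing to a subsequence, we may assume that the pullback of $\bar r$ to $\fF$ is constant. Let $R_0$ be the completed tensor product of $\Lambda$ with the universal deformation ring of the determinant of $\bar r$ on the subgroup of index two of $\fF$ corresponding to $K$. It is Noetherian \cite[Proposition~3.7]{Che14}. It maps to $P_m^*$ and acts on $\cM^*_{Q_m}$.

We now patch, including the Galois groups as in \cite{DT26}. Choose bases of the $\cM^*_{Q_m}$ that are compatible modulo $\varpi$. Choose lifts to $\fF$ of a complex conjugation, of generators of the $G_v$ for $v\in S$, and of the $\phi_v,\tau_v$. By compactness, we may pass to a subsequence along which all of the following converge:
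\begin{itemize}
\item these lifts, the kernels of $\fF\to\Gamma_m$, and the maps $\fF\to\Gamma_0$;
\item the presentations of $P_m^*$ and the universal lifts over them;
\item the matrices giving the action of $R_0$ on $\cM^*_{Q_m}$.
\end{itemize}
We obtain a quotient $\Gamma_\infty$ of $\fF$ surjecting onto $\Gamma_0$, and rings
\[
P^*=R^*_\loc[[X_1,\dots,X_a]]/(f_1,\dots,f_b)
\]
representing the lifts of $\bar r$ to $\Gamma_\infty$ with the same local conditions. We have $P^1/\varpi=P^\chi/\varpi$.

We also obtain $R_0$-modules $\cM^*_\infty$ that agree modulo $\varpi$. They are finite free over $\Lambda_\infty=\Lambda[[u_1,\dots,u_q]]$, which acts through $R_0$. The ring $R_0$ acts on $\cM^1_\infty/(u_1,\dots,u_q)$ through $\mathbf T^1_\varnothing$. By Theorem~\ref{thm:local}(i) and \eqref{eq:g},
\begin{equation}\label{eq:dim}
D:=\dim R^*_\loc+a-b=\dim\Lambda_\infty+16.
\end{equation}

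Call a point of $\Spec P^*$ \emph{automorphic} if its image in $\Spec R_0$ lies in the support of $\cM^*_\infty$. This is a closed condition, and in characteristic $p$ it does not depend on $*$.

\begin{lemma}\label{lem:thick}
Let $\fp\in\Spec P^*$ be automorphic, and suppose that its four-dimensional representation is absolutely irreducible. Then $\fp$ lies on an irreducible closed subset of dimension $D$ consisting of automorphic points.
\end{lemma}
\begin{proof}
Let $\Spec T$ be a reduced irreducible component of the support of $\cM^*_\infty$ containing the image of $\fp$. The domain $T$ is finite and torsion-free over $\Lambda_\infty$. It carries a conjugate self-dual determinant of the subgroup $\Gamma_{\infty,K}$ of index two. Its Cayley--Hamilton algebra $\mathcal E$ is finite over $T$ \cite[Proposition~3.6]{WE18}. It is an Azumaya algebra over the open set $\Omega\subset\Spec T$ where the determinant is absolutely irreducible \cite[Corollary~2.23]{Che14}.

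Let $\mathcal Y$ be the affine $T$-scheme of finite type parametrizing a homomorphism $r:\mathcal E\to M_4$ with the given determinant, together with an invertible symmetric matrix $J$ such that
\[
r(c\gamma c)\,J\,{}^tr(\gamma)=\eps^{-3}(\gamma)J\qquad(\gamma\in\Gamma_{\infty,K}).
\]
Such a pair defines a homomorphism $\Gamma_\infty\to\mathcal G_4$. Over $\Omega$, the choices of $r$ form a $\PGL_4$-torsor. The solutions $J$ of the displayed equations form a line bundle on it, on which transposition acts by a constant sign. The point $\fp$ shows that this sign is $+1$. Hence $\mathcal Y$ is smooth of relative dimension $16$ over $\Omega$.

Let $\widehat T$ be the completed local ring of $\mathcal Y$ at $\bar r$. It maps to $P^*/\fp$. Let $T'$ be its quotient by a minimal prime contained in the kernel. This prime lies over a generic point of $\mathcal Y|_\Omega$. Thus $T\subset T'$, and $\dim T'=\dim T+16=D$ by the dimension formula and excellence.

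We check that the continuous lift $r$ over $T'$ satisfies the local conditions. By Theorem~\ref{thm:hida}(ii) and passage to the limit, the characteristic polynomials of inertia at $S$ are the prescribed ones. For the same reason, the matrices
\[
r(\tau_v)-1-u_ve(r(\phi_v)),\qquad \prod_{i=1}^4\bigl(r(g_i)-\psi_{v,i}(g_i)\bigr)\quad(v\mid p,\ g_i\in I_v)
\]
have trace zero against every $r(\gamma)$. They vanish by absolute irreducibility. For $v\mid p$, the subspaces spanned by the images of the products over $i>i_0$, for $0\leq i_0\leq4$, form a $G_v$-stable filtration. Inertia acts by $\psi_{v,i}$ on its $i$th graded piece. These characters are distinct because $\Lambda\subset T'$, so each piece has dimension one. By Theorem~\ref{thm:local}(iv), we obtain a map $P^*\to T'$.

This map is surjective, since $T'$ is topologically generated by $R_0$ and the matrix entries. Its composite with $T'\to P^*/\fp$ is the projection. Hence $\Spec T'$ is the required subset.
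\end{proof}

\subsection{Connecting nearby points}
The trivial local lifts and trivial types define a map $o:R^1_\loc\to\cO$. The representation $r_N$ defines a map $P^1\to A$ above $o$. Lift its $X$-coordinates to $\mathbf a(t)\in\cO[[t]]^a$, and let $\mathsf J=(\partial f_i/\partial X_j)$.

\begin{lemma}\label{lem:jacobian}
There is a matrix $\mathsf K$ over $\cO[[t]]$ such that $\mathsf J(o,\mathbf a)\,\mathsf K\equiv\delta\cdot1_b\pmod{\fn^N}$.
\end{lemma}
\begin{proof}
Let $Y$ be a finite $A$-module, and let $\mathsf J_Y:Y^a\to Y^b$ be the induced map. For large $m$ in our subsequence, $\ker\mathsf J_Y$ is the module of $R^1_\loc$-derivations $P^1_m\to Y$. These are the cocycles with values in $\ad\otimes Y$ that vanish on $G_v$ for $v\in S$ and send $\tau_v$ into $e(r_N(\phi_v))\otimes Y$ for $v\in Q_m$.

The groups $G_v$ for $v\in S$ act trivially, so these are Selmer conditions. The dual Selmer group consists of the classes that are trivial at $v_a$, unramified at $Q_m$, and satisfy the trace conditions defining $D_{Q_m}(Y)$. If $Y'=\ad(1)\otimes Y^\vee$, its length is
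\[
\ell(D_{Q_m}(Y))-\ell(H^0(G_{v_a},Y'))+\ell(H^0(G_{F'},Y')).
\]
The Greenberg--Wiles formula and \eqref{eq:g} therefore give
\[
\ell(\ker\mathsf J_Y)=(a-b)\,\ell(Y)+\ell(D_{Q_m}(Y)).
\]
Equivalently, $\ell(\operatorname{coker}\mathsf J_Y)=\ell(D_{Q_m}(Y))$. By Lemma~\ref{lem:dual}, we have $D_{Q_m}(A/\delta)=D_{Q_m}(A)[\delta]=D_{Q_m}(A)$. Thus $\operatorname{coker}\mathsf J_A$ has the same length as its quotient by $\delta$, and it is killed by $\delta$.
\end{proof}

Let $\cO'$ be the ring of integers of a finite extension of $L$, with uniformizer $\varpi'$. We say that an $\cO$-algebra map $\xi:P^1\to\cO'$ is \emph{near} if it is congruent modulo $p^n$ to $(o,\mathbf a(t_0))$ for some $t_0\in\{0,\varpi_0\}$. The points defined by $y$ and $\rho_z$ are near.

\begin{lemma}\label{lem:hensel}
There is a point $x_0:P^1\to k[[t]]$ such that every near point lies on an irreducible component of $\Spec P^1$ through $x_0$. At $x_0$ and at every near point, $\mathsf J$ has rank $b$ and the four-dimensional representation is absolutely irreducible.
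\end{lemma}
\begin{proof}
Let $\xi$ be near, and put
\[
\mathcal B=\cO'[[t,w]]/(p^n-w\delta^2).
\]
This ring is a domain. Indeed, $p^n-w\delta^2$ reduces modulo $\varpi'$ to a unit times $wt^i$. In any factorization, one factor therefore reduces to a unit times a power of $t$. Its value at $w=0$ divides $p^n$ in $\cO'[[t]]$, so this factor is a unit.

Regard $\mathcal B$ as an $R^1_\loc$-algebra through $\xi$, and put $\mathbf a_\xi=\mathbf a+\xi(X)-\mathbf a(t_0)$. By \eqref{eq:N}, the ideal $(p^n,\fn^N)\mathcal B$ lies in $\delta^2\fm_{\mathcal B}$. Taylor expansion and Lemma~\ref{lem:jacobian} give
\begin{equation}\label{eq:newton}
f(\mathbf a_\xi+\delta\mathsf KZ)=\delta^2\bigl(\beta+Z+\Theta Z+\text{terms of degree}\geq2\text{ in }Z\bigr),
\end{equation}
where the vector $\beta$ and the matrix $\Theta$ have entries in $\fm_{\mathcal B}$. The expression in parentheses has a unique zero $Z\in\fm_{\mathcal B}^b$. We obtain a homomorphism $P^1\to\mathcal B$, whose kernel is prime.

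Specialize by $t\mapsto t_0$ and $w\mapsto p^n/\delta(t_0)^2$. Since $f(\xi)=0$, both $\beta$ and $Z$ specialize to zero, and we recover $\xi$. Specialize instead by $\varpi'\mapsto0$ and $w\mapsto0$. Then \eqref{eq:newton} becomes an equation over $k[[t]]$ that does not depend on $\xi$. Its solution defines $x_0$. Thus $\xi$ and $x_0$ both factor through $\mathcal B$, which proves the first assertion.

The point $x_0$ agrees with $r_N$ modulo $(\varpi,t\delta)$, and $\xi$ agrees with $r_N(t_0)$ modulo $p^n$. Hence $\mathsf J\mathsf K$ is $\delta$ times an invertible matrix at each of these points. By Nakayama's lemma, the span of the image of $\Gamma_{\infty,K}$ contains $\delta_0M_4$ there. As $\delta$ is admissible, the second assertion follows.
\end{proof}

\begin{proposition}\label{prop:near}
Every near point is automorphic.
\end{proposition}
\begin{proof}
At a point where $\mathsf J$ has rank $b$, the Jacobian criterion shows that $f_1,\dots,f_b$ is a regular sequence, and that $R^*_\loc\to P^*$ is flat with geometrically regular fibres. In particular, every irreducible component through such a point has dimension $D$ and characteristic zero.

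The point $y$ is automorphic by Theorem~\ref{thm:hida}. By Lemma~\ref{lem:thick}, it lies on an automorphic irreducible component $Z_y$ of $\Spec P^1$. By Lemma~\ref{lem:density}, some near point lies on $Z_y$ and on no other component. Lemma~\ref{lem:hensel} gives $x_0\in Z_y$. Hence $x_0$ is automorphic, also as a point of $\Spec P^\chi$.

Only one irreducible component of $\Spec P^\chi$ passes through $x_0$. To see this, let $\widetilde R$ be the normalization of $(R^\chi_\loc)_{\mathrm{red}}$. By Theorem~\ref{thm:local}(ii), it is a local domain with residue field $k$. Since $x_0$ lies over the closed point of $\Spec R^\chi_\loc$, the ring $P^\chi_{x_0}\otimes_{R^\chi_\loc}\widetilde R$ is local. It is normal, being flat with regular fibres over $\widetilde R$, and hence it is a domain. Its spectrum surjects onto $\Spec P^\chi_{x_0}$, which proves the claim. By Lemma~\ref{lem:thick}, this unique component is automorphic. Consequently every generalization of $x_0$ in $\Spec P^1/\varpi$ is automorphic.

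Now let $Z$ be any irreducible component of $\Spec P^1$ through $x_0$. Let $\fp$ be a generic point of its special fibre that specializes to $x_0$. It has height one, so it lies over a generic point of $\Spec R^1_\loc/\varpi$. The ring $(R^1_\loc)_{\mathrm{red}}$ is regular there by Theorem~\ref{thm:local}(iii). Thus $Z$ is the only component through $\fp$. The point $\fp$ is automorphic and its representation is absolutely irreducible, so $Z$ is automorphic by Lemma~\ref{lem:thick}. We conclude by Lemma~\ref{lem:hensel}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
By Theorem~\ref{thm:local}(iv), the restriction of $\rho$ to $G_{F'}$ and its types define a map $P^1\to C$. This map kills $u_1,\dots,u_q$. Every point of $C$ congruent to $z$ modulo $p^n$ is near. By Proposition~\ref{prop:near} and Lemma~\ref{lem:density}, every point of $\Spec C$ is automorphic. In particular, $x$ lies in the support of $\cM^1_\infty/(u_1,\dots,u_q)$, and so defines a point of $\mathbf T^1_\varnothing$. Its types are dominant, so it is classical by Theorem~\ref{thm:hida}(iii).
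\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:twists} and Corollary \ref{cor:all}}\label{sec:selmer}
Let $V$ and $j\geq2$ be as in Theorem~\ref{thm:twists}, with coefficients in a sufficiently large field $L$. Put $U=V(-2)$ and
\[
\rho_0=\eps^{j-2}\oplus U\oplus\eps^{-j-1}.
\]
We regard $\rho_0$ as a representation in $\GSp_4(\cO)$ with multiplier $\eps^{-3}$. Write $\mathbf e_1$ and $\mathbf e_4$ for basis vectors of the first and last summands. At $v\mid p$, let $U_v\subset U$ be the line given by (O). The symplectic flag
\begin{equation}\label{eq:flag}
L\mathbf e_1\subset L\mathbf e_1\oplus U_v\subset L\mathbf e_1\oplus U
\end{equation}
is stable under $G_v$. Its type is dominant, with $(h_1,\dots,h_4)=(2-j,1,2,j+1)$.

Fix an isomorphism $\overline\Q_p\simeq\mathbf C$. By the theorems of Hasse and of Blasius \cite{Bla06}, the eigenvalues of Frobenius on $\rho_0$ at a good place $w$ have absolute values
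\begin{equation}\label{eq:weights}
q_w^{2-j},\qquad q_w^{3/2},\qquad q_w^{3/2},\qquad q_w^{j+1}.
\end{equation}

\subsection{Construction of an irreducible family}
Assume for now that $d=[F:\Q]\geq2$ and that $S$ contains a place prime to $p$. Consider the lifts of $\rho_0$ to Artinian local $L$-algebras, with values in $\GSp_4$ and multiplier $\eps^{-3}$, together with stable symplectic flags lifting \eqref{eq:flag}. These flags are unique when they exist. Let $\cR$ be the complete local $L$-algebra pro-representing this functor.

At $v\mid p$, the choice of a flag contributes $4$ variables. By the local Euler characteristic formula, the ring of lifts with values in a Borel subgroup has a presentation with $6+6[F_v:\Q_p]$ more variables than relations. Combining this with Lemma~\ref{lem:presentation}, we find
\[
\cR\simeq L[[X_1,\dots,X_a]]/(f_1,\dots,f_b),\qquad a-b=2d+10.
\]
Grothendieck's connectedness theorem \cite[Expos\'e~XIII, Th\'eor\`eme~2.1]{SGA2} then gives the following. If $\Spec\cR$ is the union of two proper closed subsets $Z_1$ and $Z_2$, then
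\begin{equation}\label{eq:connected}
\dim(Z_1\cap Z_2)\geq2d+9.
\end{equation}

\begin{proposition}\label{prop:irreducible}
Suppose that a nonzero class $c\in H^1(G_{F,S},V(-j))$ is trivial at every place above $p$. Then the representation attached to some prime of $\cR$ is absolutely irreducible.
\end{proposition}
\begin{proof}
Choose $g_0\in G_{F,S}$ such that $\rho_0(g_0)$ has four distinct eigenvalues in $L$, and diagonalize the image of $g_0$ over $\cR$. Let $\tilde{\mathbf e}_1$ and $\tilde{\mathbf e}_4$ be eigenvectors lifting $\mathbf e_1$ and $\mathbf e_4$. Let $Z^+$ and $Z^-$ be the closed subschemes of $\Spec\cR$ on which the lines they span are respectively stable under $G_{F,S}$. We show that these are proper closed subsets with small intersection, and that they contain every reducible point.

The group $H^1(G_{F,S},L(2j-1))$ is nonzero by the Euler characteristic formula. The multiples of a nonzero class give an upper triangular lift over $L[[s]]$, which preserves \eqref{eq:flag} and does not lie in $Z^-$.

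The unipotent radical $N^-$ of the stabilizer of $L\mathbf e_4$ is a central extension of $\operatorname{Hom}(U,L(-j-1))\simeq V(-j)$ by $L(1-2j)$. By Lemma~\ref{lem:soule}, $c$ lifts to a cocycle with values in $N^-$. At each $v\mid p$ its class comes from $H^1(G_v,L(1-2j))$. Using the same lemma, we modify the lift so that all these local classes are trivial. The resulting representation is $N^-$-conjugate to $\rho_0$ on each such $G_v$. Conjugating it and its flags by $\operatorname{diag}(s^{-1},1,1,s)$ gives a map $\cR\to L[[s]]$. Since $c\neq0$, it does not factor through $Z^+$ modulo $s^2$. Thus neither $Z^+$ nor $Z^-$ is the whole space.

On $Z^+\cap Z^-$ the representation is the sum of two dual characters and a deformation of $U$. We bound its tangent space at $\rho_0$. The centralizer of $\rho_0$ in $\fsp_4$ is a line, so the coboundaries contribute $9$. The character contributes $\dim H^1(G_{F,S},L)$. This is at most $d-1$ by class field theory, because $F$ has a unit of infinite order. The deformation of $U$ contributes at most $d$ by Lemma~\ref{lem:adjoint}. Hence
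\[
\dim(Z^+\cap Z^-)\leq2d+8.
\]
By \eqref{eq:connected}, there is a prime $\fp$ outside $Z^+\cup Z^-$.

Suppose that the representation at $\fp$ is not absolutely irreducible. A proper nonzero stable subspace is spanned by eigenvectors of $g_0$. It therefore comes from a stable direct summand over $\cR/\fp$, which reduces to a subrepresentation of $\rho_0$. Now $U$ is absolutely irreducible, and orthogonal complements of stable summands are stable. As $\fp\notin Z^+\cup Z^-$, it follows that the span of $\tilde{\mathbf e}_1$ and $\tilde{\mathbf e}_4$ and its complement are stable.

At each $v\mid p$, the first step of the flag projects to a $G_v$-stable line in this span that lifts $L\mathbf e_1$. Such a line is unique over every Artinian quotient of $\cR/\fp$. The obstruction to lifting a globally stable line through a small extension of such quotients lies in $H^1(G_{F,S},L(1-2j))$. It is trivial at every $v\mid p$, and so vanishes by Lemma~\ref{lem:soule}. By induction, $L\mathbf e_1$ lifts to a globally stable line over $\cR/\fp$. Then $\fp\in Z^+$, a contradiction.
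\end{proof}

\begin{lemma}\label{lem:model}
Under the hypothesis of Proposition~\ref{prop:irreducible}, there are $C$, $\rho$ and $x$ satisfying the hypotheses of Theorem~\ref{thm:family}, with $\rho_x=\rho_0$.
\end{lemma}
\begin{proof}
Let $R$ be the complete Noetherian local $\cO$-algebra parametrizing a lift of $\rho_0\bmod\varpi$ with multiplier $\eps^{-3}$, together with lifts of its residual types. The data over any Artinian quotient of $\cR$ take values in a local $\cO$-order, so there is a natural map $R\to\cR$. Let $C$ be the image of $R$ in $\cR/\fp$, with $\fp$ as in Proposition~\ref{prop:irreducible}. It is a domain with an $\cO$-point $x$ corresponding to $\rho_0$, and its representation $\rho$ is generically absolutely irreducible.

Hypothesis (i) holds by construction. The element in (H) acts on the reduction of $\rho_0$ with eigenvalues $1,1,\alpha,\alpha^{-1}$, where $\alpha\neq\pm1$. This gives (iii).

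For (ii), let $G_1$ be the intersection of the finitely many open subgroups of index at most four in $G_{F,S}$. The representation $\rho_0$ has the following three properties. Some element of its image is congruent to $1$ modulo $p$ and has distinct eigenvalues, because its types are dominant. Its trace does not vanish identically on any coset of $G_1$, by \eqref{eq:weights} and Chebotarev's theorem. The eigenvalues of some element do not form a geometric progression, again by \eqref{eq:weights}. All three properties persist at points sufficiently close to $x$. By Lemma~\ref{lem:density}, we can choose such a point $z$ with $\rho_z$ absolutely irreducible.

By the first property, the identity component of the Zariski closure of the image of $\rho_z$ acts without multiplicities. If it acted reducibly, $\rho_z$ would be induced from a proper subgroup containing $G_1$. Its trace would then vanish on a coset of $G_1$, contrary to the second property. The derived group of the identity component is therefore $\Sp_4$ or $\operatorname{Sym}^3\SL_2$. Every element of the normalizer of the latter has eigenvalues in geometric progression, so the third property excludes it. As the multiplier has infinite order, the image is Zariski dense in $\GSp_4$.
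\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:twists}]
We first show that
\begin{equation}\label{eq:injective}
H^1(G_{F,S},V(-j))\longrightarrow\bigoplus_{v\mid p}H^1(G_v,V(-j))
\end{equation}
is injective. Inflation and restriction are injective here. We may therefore enlarge $S$, and replace $F$ by a totally real quadratic extension linearly disjoint from the field cut out by $\overline V$ and $\zeta_p$. The assumptions of the preceding subsection then hold.

Suppose that \eqref{eq:injective} is not injective. By Lemma~\ref{lem:model} and Theorem~\ref{thm:family}, $\rho_0|_{G_K}$ is attached to an automorphic representation $\Pi$ of a definite unitary group. At a split unramified place $w$, the component $\Pi_w$ is a unitary unramified representation of $\GL_4(K_w)$. By \eqref{eq:weights}, its Satake parameters have absolute values $q_w^\lambda$ with
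\[
\lambda=j-\tfrac12,\quad 0,\quad 0,\quad \tfrac12-j.
\]
By Tadi\'c's classification \cite{Tad86}, a unitary unramified representation of $\GL_4$ with an exponent at least $\frac32$ is a character, and its exponents are $\pm\frac32,\pm\frac12$. Since $j\geq2$, this is a contradiction.

For every finite place $v$ we have $H^0(G_v,V(-j))=0$. This follows from the Hodge--Tate weights if $v\mid p$, and from the weights of Frobenius otherwise. For $v\mid p$ the tangent space $D_{\mathrm{dR}}/\operatorname{Fil}^0$ of $V(-j)$ is zero as well. Hence $H^1_f(G_v,V(-j))=0$ for all $v$, and \eqref{eq:injective} gives $H^1_f(F,V(-j))=0$.

The Tate dual of $V(-j)$ is $V(j)$. By local duality, $H^2(G_v,V(j))=0$ and $H^1_f(G_v,V(j))=H^1(G_v,V(j))$ for all $v$. Poitou--Tate duality and the injectivity of \eqref{eq:injective} now give $H^2(G_{F,S},V(j))=0$. Each complex conjugation has eigenvalues $1$ and $-1$ on $V$. The Euler characteristic formula therefore gives $\dim H^1_f(F,V(j))=\dim H^1(G_{F,S},V(j))=[F:\Q]$.
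\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $T=T_pE$ and $\Gamma=\Gal(F_\infty/F)$. Let $\mathbf H^2=\varprojlim H^2(G_{F_i,S},T)$, where $F_i$ runs through the layers of $F_\infty$. This is a finitely generated $\Z_p[[\Gamma]]$-module. Take $j\geq2$ divisible by $p-1$, so that $\eps^j$ is a character of $\Gamma$. Since $G_{F,S}$ has $p$-cohomological dimension at most two,
\[
\mathbf H^2(j)_\Gamma\simeq H^2(G_{F,S},T(j)).
\]
The right side is finite by Theorem~\ref{thm:twists}, so $\mathbf H^2$ is a torsion module. By \cite[Proposition~1.3.2]{PR95}, this is equivalent to Conjecture~\ref{conj:wl}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
The hypothesis on the image excludes complex multiplication. Let $F^+/F$ be finite and totally real. The image of $G_{F^+}$ in $\GL(E[p])$ contains all $\SL_2(\F_p)$-conjugates of a complex conjugation, and hence contains $\SL_2(\F_p)$. The image of $G_{F^+(\zeta_p)}$ contains the commutator subgroup of $\SL_2(\F_p)$, and so has an element of order four. Thus (O) and (H) hold over $F^+$, for $E$ and for all its quadratic twists. This proves the totally real case.

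Let $F''/F$ be CM, with maximal totally real subfield $F^+$. By Shapiro's lemma, $H^2(G_{F'',S},V_pE(j))$ is the sum of the corresponding groups over $F^+$ for $E$ and its quadratic twist, provided that $S$ contains the places ramified in $F''/F^+$. Both vanish for $j\geq2$ by Theorem~\ref{thm:twists}. The proof of Theorem~\ref{thm:main} then applies over $F''$, and Conjecture~\ref{conj:wl} does not depend on $S$.
\end{proof}

\begin{remark}
Condition (H) is used only to obtain Taylor--Wiles places at which $\bar r$ has a simple eigenvalue. This keeps the ranks in Theorem~\ref{thm:hida}(i) bounded. Condition (O) is used in an essential way, through Hida's control theorem.
\end{remark}

\end{document}
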